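# An Asymptotically Exact Threshold for the Breakup of Invariant Tori in Hamiltonian Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the threshold of the breakup of an invariant torus when one resonance is much stronger than the others. For the Escande–Doveil Hamiltonian with amplitudes $M$ and $P$, the golden torus first breaks at
$$P_c=32\,|\sin\pi\gamma|\,M^{3/2}e^{-2\pi\gamma\sqrt M}\,\big[1+O(M^{-1/2+\zeta})\big],\qquad M\to\infty,$$
for every $\zeta>0$, where $\gamma=(1+\sqrt5)/2$. The proof gives matching KAM and converse KAM bounds and uses no computer. It covers almost every frequency and a generic analytic perturbation. We also prove that in this limit the amplitudes of the exact torus obey the two-resonance recursion, whose unstable eigenvalue is $\gamma^2$.

## I. Introduction

Chandre, Jauslin and Benfatto [1], building on Escande and Doveil [2], argued that the breakup of the golden torus is controlled by two resonances at each scale. Their case rests on two observations:

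(1) For two waves of equal amplitude, their truncated renormalization reproduces within 5% the threshold given by Greene's criterion [3].

(2) A counting of orders suggests the recursion
$$M'=k_1MP,\qquad P'=k_2MP^2, \tag{1.1}$$
whose nontrivial fixed point has the unstable eigenvalue $\gamma^2$.

Neither observation comes with an error bound. Koch has since constructed the trivial and the nontrivial fixed points of an exact renormalization, the latter with a computer [4]. These results are local and do not locate the threshold of the two-wave family. Computer-assisted proofs treat individual models. They reach 92% of the numerical threshold for equal waves [5], and existence at $0.9716$ [6] against non-existence at $0.9718$ [7] for the standard map.

When one wave dominates, the torus lies near its separatrix, and the natural tool is the separatrix map [8]. Rigorous estimates of the stochastic layer of this map are given in Ref. [9]. The work closest to ours is that of Shevchenko [10]. For slow sinusoidal forcing, he argued heuristically that orbits follow sinusoidal curves, and that the layer ends where such a curve touches the singular line of the map. This picture suggests the constant in the abstract. The difficulty is that perturbation theory is singular at the point of contact.

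In this article, we control that singularity and obtain upper and lower bounds whose ratio tends to one, at an explicit rate. We know of no earlier bounds of this kind for the golden torus of the two-wave Hamiltonian. We consider
$$H(p,x,t)=\tfrac12p^2+\lambda^2(\cos x-1)+\mu f(x,t), \tag{1.2}$$
where $f$ is real analytic and $2\pi$-periodic in both variables. Subtracting a function of $t$, we assume $f(0,t)=0$. The choice $f=\cos(x-t)-\cos t$ gives the Hamiltonian (4.1) of Ref. [1], with independent amplitudes $M=\lambda^2$ and $P=\mu$. The variables are related by $x=\varphi_1$, $t=-\varphi_2$, $p=A_1+\omega$.

A *torus of frequency* $\omega>0$ is an invariant graph of a continuous periodic function $p(x,t)$ on which $x(t)/t\to\omega$. The *critical coupling* $\mu_c$ is the supremum of the $\bar\mu$ such that this torus exists for all $\mu\in(0,\bar\mu]$.

We write $T=2\pi/\omega$, $\|\theta\|=\operatorname{dist}(\theta,2\pi\mathbb Z)$, and $\langle\cdot\rangle$ for the mean over a period. We assume that $\omega$ is of *Roth type*: $\inf_{k\ge1} k^{1+a}\|kT\|>0$ for every $a>0$. This includes almost every number and all algebraic irrationals. Define $G_0$ by
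$$G_0(t)-G_0(t-T)=g_0(t):=\int_0^{2\pi}\frac{f_t(x,t)}{2\sin(x/2)}\,dx,\qquad \min G_0=0. \tag{1.3}$$
We assume that $G_0$ has one zero per period, with $G_0''>0$ there. This condition on $f$ is open. It is also dense, since adding multiples of $\cos(x-t-t_0)-\cos(t+t_0)$ to $f$ adds an arbitrary first harmonic to $G_0$. Put
$$\mu_*=32\,\lambda^3\exp\big(-\lambda T-\langle\log G_0\rangle\big). \tag{1.4}$$

**Theorem 1.** *Fix $\zeta\in(0,1)$ and $K>0$. For all large $\lambda$:*

*(a) If $0<\mu\le(1-\lambda^{-1+\zeta})\mu_*$, then $H$ has a real-analytic torus of frequency $\omega$.*

*(b) Let $\lambda^{-1+\zeta}\le\ell\le K$. For all $\sigma\in[0,\ell]$ outside a set of measure $O(\ell/\log\lambda)$, the Hamiltonian with $\mu=e^\sigma\mu_*$ has no torus of frequency $\omega$.*

*In particular, $\mu_c=\mu_*\,[1+O(\lambda^{-1+\zeta})]$.*

The theorem does not apply to $M=P$, and it does not exclude that the torus reappears at exceptional couplings above $\mu_c$.

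In Sec. II, we construct a canonical transformation adapted to the point of contact. In Sec. III, we rescale around this point and prove that the torus exists. In Sec. IV, we prove non-existence, determine the critical coupling and derive the recursion (1.1). The return map is computed in the Appendix.

## II. KAM transformation

Set $\varepsilon=1/\lambda$ and $\xi=\zeta/6$. Constants $c,C>0$ depend only on $f,\omega,\zeta,K$, and $\lambda$ is large. Images under a map carry a subscript $+$, and primes denote derivatives.

### A. The return map

**Lemma 1.** *Let $e^{-2\lambda T}\le\mu\le e^{-\lambda T/2}$. The section $\{x=\pi \bmod 2\pi,\ p>0\}$ has coordinates $(t,E)$ with the following properties.*

*(i) For $|\operatorname{Im}t|\le c$, $\operatorname{Re}E\ge\lambda^{-2}$ and $|E|\le\lambda^{1/2}$, the return map is analytic, exact symplectic for $E\,dt$, and given by*
$$t_+=t+\varepsilon\log\frac{32\lambda^3}{\mu E}+O(e^{-c\lambda}),\qquad E_+=E+g(t_+)+O(e^{-c\lambda}). \tag{2.1}$$
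*Here $g$ is independent of $\mu$, $\langle g\rangle=0$, and $g=g_0+O(\varepsilon)$ on a fixed strip.*

*(ii) For real data in this domain, $x$ increases during the turn. The time $t(x)$ at which it reaches a given value satisfies $\partial_tt(x)=1+O(e^{-c\lambda})$ and $\partial_Et(x)=O(\varepsilon/E)$.*

*(iii) For each real $t$, there is an orbit with $x$ bounded in the past that crosses the section at time $t$, with $E=g(t)+O(e^{-c\lambda})$.*

This is the classical separatrix map [8,9]. The Appendix proves it with the uniformity in $\lambda$ that we need.

### B. Small denominators

Put
$$\delta_k=\frac1{k(1+\varepsilon k)},\qquad L=1+\sup_{k\ge1}\frac{\delta_k}{\|kT\|},\qquad\Lambda=L\log^2\lambda .$$
The Roth condition gives $\Lambda=\lambda^{o(1)}$. We write $A\lesssim B$, or $A=\tilde O(B)$, when $|A|\le C\Lambda^CB$.

A period $\Theta$ is *admissible* if $|\Theta-T|\le\lambda^{-1/2}$ and $\|k\Theta\|\ge\delta_k/\Lambda$ for all $k\ge1$. The period $T$ is admissible.

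**Lemma 2.** *For $\Delta\le\lambda^{-1/2}$, the non-admissible periods in $[T-\Delta,T]$ have measure $O(\Delta/\log\lambda)$.*

*Proof.* Such a period lies within $\delta_k/(k\Lambda)$ of some $2\pi l/k$, and we may take $l/k$ reduced. This radius is at most half of $|T-2\pi l/k|$. Hence
$$\delta_k/(kL)\le|T-2\pi l/k|\le2\Delta .$$
A dyadic block $Q\le k<2Q$ contains at most $4\Delta Q^2+1$ such fractions, and each removes a length at most $2\delta_Q/(Q\Lambda)$. The terms $4\Delta Q^2$ contribute $O(\Delta\log\lambda/\Lambda)$ in total. The terms $1$ occur only in blocks with $\delta_Q/Q\le16L\Delta$, and their contributions decrease geometrically. They add up to $O(L\Delta/\Lambda)$. ∎

For admissible $\Theta$, define $G$ by
$$G(t)-G(t-\Theta)=g(t),\qquad\min G=0.$$
The Fourier series show that, on a fixed strip, $G-G_0\lesssim\varepsilon+|\Theta-T|$, and that $G$ has Lipschitz constant $\tilde O(1)$ in $\Theta$. Thus $G$ has a single nondegenerate zero, which we move to $t=0$. Then $G=(1-\cos t)e^{\Gamma(t)}$, where $\Gamma$ is bounded and has the same Lipschitz property.

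For $\lambda^{-1+\xi}\le s\le1$, define
$$E_0=s^2+G,\qquad m=\langle\log E_0\rangle,\qquad\mu(\Theta,s)=32\lambda^3e^{-\lambda\Theta-m}. \tag{2.2}$$
The factorization of $G$ shows that $m$ has Lipschitz constant $\tilde O(1)$ in $\Theta$. It also gives
$$m-\langle\log G_0\rangle=O(s)+\tilde O(\varepsilon+|\Theta-T|). \tag{2.3}$$

The small parameter of the construction is
$$\kappa=\varepsilon/s\le\lambda^{-\xi}.$$
We work in the strip $|\operatorname{Im}\theta|\le as$. The constant $a>0$ is small and will be decreased a bounded number of times without notice. With $d(\theta)=s+\|\operatorname{Re}\theta\|$, we have there
$$cd^2\le\operatorname{Re}E_0\le|E_0|\le Cd^2,\qquad|G'|\le Cd. \tag{2.4}$$
From here until Proposition 6, we use about $G$ only these bounds and its boundedness on a fixed strip.

Write $\nabla u=u(\cdot+\Theta)-u$. Let $\nabla^{-1}\phi$ be the solution of $\nabla u=\phi-\langle\phi\rangle$ with zero mean.

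**Lemma 3.** *Let $\phi,\psi$ be periodic and analytic in the strip, with $\phi',\psi'\lesssim1/d$ and $\langle\psi\rangle=0$. Then*
$$\nabla^{-1}\phi\lesssim1,\qquad\nabla^{-1}\big(\psi\,\nabla^{-1}\phi\big)\lesssim1 .$$

*Proof.* Put $\beta_k=(|k|\,\|k\Theta\|)^{-1}$. For $Q\le k<2Q$, the points $k\Theta$ are at distance at least $\delta_{2Q}/\Lambda$ from each other and from $0$. So this block contributes at most $C\Lambda(1+\varepsilon Q)\log2Q$ to $\sum\beta_k$. Since $s\ge\varepsilon$,
$$\sum_{k\ne0}\beta_ke^{-cs|k|}\lesssim1. \tag{2.5}$$
The integral of $1/d$ over a period is $\tilde O(1)$. Hence the Fourier coefficients satisfy $\phi_k,\psi_k\lesssim e^{-as|k|}/|k|$ for $k\ne0$, and the first bound follows.

On a smaller strip, the second function is bounded by $\tilde O(1)$ times
$$\sum_{\substack{j,l\neq0\\k=j+l\ne0}}\beta_j\beta_l\beta_k\,|k|\,\|l\Theta\|\;e^{-cs(|j|+|l|+|k|)} .$$
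Either $|k|\le2|l|$ or $|k|\le2|j|$. In the second case we use $\|l\Theta\|\le\|j\Theta\|+\|k\Theta\|$. In both cases
$$|k|\,\|l\Theta\|\le2(\beta_j^{-1}+\beta_l^{-1}+\beta_k^{-1}).$$
Any two of the three indices determine the third, so (2.5) bounds the sum. ∎

### C. The change of coordinates

Take $\mu=\mu(\Theta,s)$ and put $I=E-G(t)$. Up to $O(e^{-c\lambda})$, the map (2.1) becomes
$$t_+=t+\Theta+\varepsilon v,\qquad I_+=I+D, \tag{2.6}$$
where
$$v(t,I)=m-\log\big(I+G(t)\big),\qquad D(t,I)=G(t)-G(t+\varepsilon v).$$
We look for an almost invariant curve near $I=s^2$. Let $v_0=m-\log E_0$. By (2.4),
$$\langle v_0\rangle=0,\qquad v_0\lesssim1,\qquad v_0'\lesssim d^{-1},\qquad v_0''\lesssim d^{-2}.$$
The function $G'v_0=E_0'(m-\log E_0)$ is a derivative, so it has zero mean. Define
$$\begin{aligned}
&u=\nabla^{-1}v_0,\qquad \nabla I_1=-G'v_0,\qquad I_1(0)=0,\\
&I_2=I_1'u+\nabla^{-1}\big(\tfrac12G'v_0^2-I_1v_0\big)' .
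\end{aligned} \tag{2.7}$$
Since $(G'v_0)''\lesssim1/d$, Lemma 3 gives $u\lesssim1$ and $I_1'\lesssim1$. Hence $I_1\lesssim d$.

To bound $I_2$, we write
$$\big(\tfrac12G'v_0^2-I_1v_0\big)'=\big[(\tfrac12G'v_0^2)'-I_1v_0'\big]+v_0\,\nabla^{-1}(G'v_0)' .$$
The derivative of the bracket is $\tilde O(1/d)$. The two parts of Lemma 3 therefore give $I_2\lesssim1$.

Using $\nabla(I_1'u)=-(G'v_0)'u+[I_1'-(G'v_0)']v_0$, we find
$$\nabla I_2=-(G'v_0)'u-v_0'I_1-\tfrac12G''v_0^2. \tag{2.8}$$
Set
$$h=\theta+\varepsilon u,\qquad Y=s^2+\varepsilon I_1+\varepsilon^2I_2 .$$
By the Cauchy estimates, $h'-1\lesssim\kappa$, $h''\lesssim\varepsilon/s^2$ and $Y'\lesssim\varepsilon$.

**Proposition 4.** *Introduce the canonical coordinates $t=h(\theta)$, $I=Y(\theta)+J/h'(\theta)$. For $|\operatorname{Im}\theta|\le as$ and $|J|\le\min(ad^2,2s^2)$, the return map is exact symplectic and satisfies*
$$\begin{aligned}
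\theta_+&=\theta+\Theta-\varepsilon\log\big(1+J/E_0(\theta)\big)+\tilde O(\varepsilon^2/d),\\
J_+&=J+\tilde O(\varepsilon s^2/d).
\end{aligned} \tag{2.9}$$

*Proof.* The form $E\,dt-J\,d\theta$ is closed, so exactness is preserved. On the stated domain,
$$E=E_0+J+\tilde O(\varepsilon d),$$
and $\varepsilon d\le\kappa d^2$. Thus $E$ satisfies the bounds (2.4) of $E_0$, and Lemma 1 applies. Since $\nabla u=v_0$,
$$t_+=h(\theta+\Theta)-\varepsilon\log(1+J/E_0)+\tilde O(\varepsilon^2/d).$$
Inverting $h$ adds an error $\tilde O(\kappa\varepsilon|J|/d^2)=\tilde O(\varepsilon^2/d)$. This proves the first line of (2.9). In particular, $\theta_+-\theta-\Theta\lesssim\varepsilon s/d$.

For the second line, expand
$$D=-\varepsilon G'v-\tfrac12\varepsilon^2G''v^2+\tilde O(\varepsilon^3).$$
At $(\theta,s^2)$, the $I$-derivative of $G'v$ equals $v_0'$. The derivatives $\partial_t^2$, $\partial_t\partial_I$, $\partial_I^2$ of $G'v$ are $\tilde O(d^{-1})$, $\tilde O(d^{-2})$, $\tilde O(d^{-3})$ respectively. The derivatives $\partial_t$, $\partial_I$ of $G''v^2$ are $\tilde O(d^{-1})$, $\tilde O(d^{-2})$. Moreover $h-\theta\lesssim\varepsilon$ and $Y-s^2\lesssim\varepsilon d$. Taylor's formula, with (2.7) and (2.8), gives
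$$D(h,Y)=\varepsilon\nabla I_1+\varepsilon^2\nabla I_2+\tilde O(\varepsilon^3/d).$$
Since $\partial_ID\lesssim\varepsilon/d$, it follows that
$$I_+=Y(\theta+\Theta)+J/h'(\theta)+\tilde O(\varepsilon s^2/d).$$
Finally, $J_+=h'(\theta_+)[I_+-Y(\theta_+)]$, where
$$Y(\theta_+)-Y(\theta+\Theta)\lesssim\varepsilon^2s/d,\qquad h'(\theta_+)-h'(\theta)=\varepsilon v_0'+\tilde O(\varepsilon^2/sd)\lesssim\varepsilon/d .$$
These bounds give the second line. ∎

## III. Rescaling and iteration

We magnify the neighborhood of the point of contact by setting $X=\theta/s$ and $Z=J/s^2$, on the domain $|\operatorname{Im}X|\le a$, $|Z|\le a$. Let $R$ be the translation of $X$ by $\Theta/s$, and introduce the weight $w=s/d$. By (2.9), the return map is
$$F_1=R\circ(\mathrm{id}+V_1),\qquad V_1=\Big(-\kappa\log\big(1+\tfrac{s^2Z}{E_0}\big)+\tilde O(\kappa^2w),\ \tilde O(\kappa w)\Big). \tag{3.1}$$
The weight has three properties.

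- It satisfies $\langle w\rangle\lesssim s\le Cw$.
- It changes by a bounded factor when $X$ moves by $O(1)$. So the Cauchy estimates in $(X,Z)$ preserve bounds of the form $\tilde O(w)$.
- If $\phi\lesssim w$, then $\partial_\theta\phi\lesssim1/d$, and Lemma 3 gives $\nabla^{-1}\phi\lesssim1$.

The last property lets us average without losing a power of $s$.

**Lemma 5.** *Fix $n\ge1$. Let $F_n=R\circ(\mathrm{id}+(\Psi_n(Z),0)+V_n)$ be real analytic and exact symplectic, with $\Psi_n\lesssim\kappa s$ and $V_n=(A,B)\lesssim\kappa^nw$. There is a real-analytic exact symplectic map $\Phi_n=\mathrm{id}+\tilde O(\kappa^n)$ such that $F_{n+1}=\Phi_n^{-1}F_n\Phi_n$ has the same form, with*
$$\Psi_{n+1}=\Psi_n+\langle A\rangle,\qquad V_{n+1}\lesssim\kappa^{n+1}w .$$
*The map $\Phi_n$ is the time-one map of a vector field whose first component is $\nabla^{-1}A$.*

*Proof.* Area preservation and exactness give
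$$A_X+B_Z=(\Psi_n'+A_Z)B_X-A_XB_Z\lesssim\kappa^{n+1}w,\qquad\langle B\rangle=-\langle BA_X\rangle\lesssim\kappa^{n+1}w .$$
Let $W$ be the periodic function with zero mean in $X$ defined by
$$W_Z=A-\langle A\rangle,\qquad W_X(X,0)=-(B-\langle B\rangle)(X,0).$$
Integrating the first estimate in $Z$, we see that its Hamiltonian vector field is
$$\mathcal W=(W_Z,-W_X)=V_n-(\langle A\rangle,0)+\tilde O(\kappa^{n+1}w).$$
The field $\mathcal X=\nabla^{-1}\mathcal W$ is Hamiltonian and is $\tilde O(\kappa^n)$. Let $\Phi_n$ be its time-one map.

The map $\hat\Phi=R^{-1}\Phi_nR$ is the time-one map of $\mathcal X+\mathcal W$. Gronwall's inequality gives $\hat\Phi-\Phi_n=\mathcal W+\tilde O(\kappa^{2n}w)$. Therefore
$$\big(\mathrm{id}+(\Psi_n,0)+V_n\big)\circ\Phi_n=\hat\Phi+(\Psi_{n+1},0)+\tilde O(\kappa^{n+1}w).$$
Now apply $\hat\Phi^{-1}$. Its differential is the identity up to $\tilde O(\kappa^n)$, and $\Psi_{n+1}\lesssim\kappa w$. The result, which is $R^{-1}F_{n+1}$, has the stated form. ∎

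We conclude with the a posteriori KAM theorem of Ref. [11]. In the version of Ref. [6, Sec. 2.3], the constants depend polynomially on the data. Applied to the circle $Z=0$, it gives the following statement.

> For Diophantine $T$ there is $C_0$ with this property. Let $r\le\frac12$, and let $F$ be real analytic and exact symplectic on $|\operatorname{Im}\theta|\le r$, $|Z|\le r$. Suppose that $F$ is within $\epsilon_0\le r^{C_0}$ of $(\theta+T+\Psi(Z),Z)$, where $\Psi$ is real analytic, $|\Psi|\le1$, $\Psi(0)=0$ and $|\Psi'(0)|\ge r$. Then there is a real-analytic embedding $\mathcal K$ with $F\circ\mathcal K=\mathcal K(\cdot+T)$, at $C^1$ distance at most $r^{-C_0}\epsilon_0$ from $\theta\mapsto(\theta,0)$.

**Proposition 6.** *For $\mu=\mu(T,s)$, the Hamiltonian has a real-analytic torus of frequency $\omega$. Its orbits cross the section at times $\theta+\varepsilon U(\theta)$, where $\theta$ advances by $T$ at each turn and $U=u+\tilde O(\kappa)$.*

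*Proof.* Start from $\Psi_1=0$ and iterate Lemma 5. For each fixed $n\ge2$,
$$\Psi_n(Z)=-\kappa\big\langle\log(1+s^2Z/E_0)\big\rangle+\tilde O(\kappa^2s).$$
By (2.4), $\langle s^2/E_0\rangle\ge cs$. Hence $\Psi_n'\le-c\kappa s$ on a real interval $|Z|\le a$, and $\Psi_n$ has a real zero $Z_*\lesssim\kappa$.

In the variables $(\theta,Z-Z_*)$, the twist has modulus at least $c\varepsilon s\ge\lambda^{-3}$, and the remainder is $\tilde O(\lambda^{-n\xi})$. Take $r=\lambda^{-3}$, and fix $n$ with $n\xi>3C_0+4$. The KAM theorem gives an invariant curve within $\lambda^{-3}$ of $Z=Z_*$ in the $C^1$ norm.

We now undo the transformations. Along the curve, $Z$ stays $\tilde O(\kappa)$. The maps $\Phi_j$ with $j\ge2$ move $X$ by $\tilde O(\kappa^2)$. So does $\Phi_1$, because the first component of (3.1) is $\tilde O(\kappa(|Z|+\kappa)w)$. Thus $\theta$ moves by $\tilde O(\varepsilon\kappa)$, and $U=u+\tilde O(\kappa)$.

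On the curve we have $dt/d\theta=1+\tilde O(\kappa)$, $dE/d\theta\lesssim d$ and $E\ge cd^2$. By Lemma 1(ii), the time of passage through any given $x$ has $\theta$-derivative $1+\tilde O(\kappa)$. The orbits through the curve therefore form an analytic graph over $(x,t)$. Their mean time per turn is $T$. ∎

## IV. Determination of the critical coupling; the two-resonance fixed point

### A. Non-existence

As in converse KAM theory [12], we compare an invariant graph with a single orbit. We choose the orbit that leaves the saddle at the zero of $G$.

**Proposition 7.** *Let $\Theta$ be admissible, $s=\lambda^{-1+\xi}$ and $\mu=\mu(\Theta,s)$. If $\Theta\le T-\lambda^{-2+5\xi}$, there is no torus of frequency $\omega$.*

*Proof.* Put $Q=\lambda^{1-2\xi}$. By admissibility, each denominator $N\le Q$ of the continued fraction of $\Theta/2\pi$ is followed by one that is at most $4\pi\Lambda N$. One of the last two convergents with denominator at most $Q$ lies above $\Theta/2\pi$. Call it $l/N$. Then
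$$\frac{Q}{(4\pi\Lambda)^2}\le N\le Q,\qquad\frac1{2\Lambda N}\le2\pi l-N\Theta\le\frac{2\pi}N. \tag{4.1}$$

Let $\tilde x(t)$ be the orbit of Lemma 1(iii) that crosses the section at $t_1=\Theta$. Denote its successive crossings by $(\theta_j,J_j)$, at times $t_j$. Since $g(\Theta)=G(\Theta)$, it starts with $I=O(e^{-c\lambda})$. Also $I_1(\Theta)=I_1(0)-G'(0)v_0(0)=0$. Hence
$$\theta_1=\Theta+\tilde O(\varepsilon),\qquad J_1=-s^2[1+o(1)].$$
We claim that, for $j\le N+2$,
$$|\theta_j-\theta_1-(j-1)\Theta|\le\varepsilon,\qquad|J_j+s^2|\le s^2/2. \tag{4.2}$$

The points $j\Theta$, $0\le j\le N+2$, are separated by at least $c/(\Lambda N)$, which is much larger than $s$. As long as (4.2) holds, we therefore have $d_j:=d(\theta_j)\ge\frac12\|j\Theta\|$, and Proposition 4 applies. The separation also gives
$$\sum d_j^{-1}\lesssim N,\qquad\sum d_j^{-2}\lesssim N^2 .$$
By (2.9), the accumulated change of $J$ is $\tilde O(\varepsilon s^2N)=o(s^2)$. The accumulated deviation of $\theta$ is $\tilde O(\varepsilon s^2N^2+\varepsilon^2N)=o(\varepsilon)$. This proves (4.2) by induction.

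It follows that $t_j=j\Theta+\tilde O(\varepsilon)$. By (4.1), $t_{N+1}<t_1+2\pi l<t_{N+2}$, and so
$$\tilde x(t_1+2\pi l)>\tilde x(t_1)+2\pi N. \tag{4.3}$$

Suppose that a torus of frequency $\omega$ exists. Let $x(t)$ be its orbit with $x(t_1)=\tilde x(t_1)$. The orbit $\tilde x$ is bounded in the past, so it does not lie on the torus. By invariance, its momentum is either always above the graph or always below it.

In the first case, $\tilde x-x$ has a positive derivative at each of its zeros. Then $\tilde x<x$ for $t<t_1$, and $\tilde x\to-\infty$ in the past, which is false. So the momentum is below the graph, and the same argument gives $x>\tilde x$ for $t>t_1$.

Thus $x$ also satisfies (4.3). Orbits on the graph keep their order, so $\omega\ge N/l$. By (4.1),
$$T\le\frac{2\pi l}N\le\Theta+\frac{2\pi}{N^2}<\Theta+\lambda^{-2+5\xi},$$
a contradiction. ∎

### B. Proof of Theorem 1

(a) By (2.3), $\mu(T,\lambda^{-1+\xi})\ge(1-\lambda^{-1+\zeta})\mu_*$. The function $\mu(T,s)$ is continuous in $s$. So Proposition 6 covers all couplings between $\mu(T,1)$ and this value.

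For smaller couplings, replace $(\mu,f)$ by $(\mu/b,bf)$ with $0<b\le1$, which leaves $H$ unchanged. Take $s=1$. Then $G$ becomes $bG$, and the bounds (2.4) hold uniformly in $b$. Proposition 6 gives a torus at
$$\mu=32\lambda^3\,b\,\exp\big(-\lambda T-\langle\log(1+bG)\rangle\big).$$
These values fill the interval $(0,\mu(T,1)]$.

(b) Take $s=\lambda^{-1+\xi}$. Let $\mathcal A$ be the set of admissible periods in $[T-\varepsilon\ell,\ T-\lambda^{-2+5\xi}]$. Since $\ell\ge\lambda^{-1+6\xi}$, Lemma 2 shows that $\mathcal A$ has measure $\varepsilon\ell\,[1-O(1/\log\lambda)]$. On $\mathcal A$, by (2.2) and (2.3),
$$\sigma(\Theta):=\log\frac{\mu(\Theta,s)}{\mu_*}=\lambda(T-\Theta)+\tilde O(s).$$
Because $m$ is Lipschitz in $\Theta$, the difference quotients of $\sigma$ are $-\lambda+\tilde O(1)$. Thus $\sigma(\mathcal A)$ has measure at least $\ell\,[1-O(1/\log\lambda)]$. It lies within $\tilde O(s)$ of $[0,\ell]$, and $s\le\lambda^{-5\xi}\ell$. Proposition 7 excludes the torus at each of these couplings.

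The estimate of $\mu_c$ follows from (a) and from (b) with $\ell=\lambda^{-1+\zeta}$. ∎

### C. Two waves

For $f=\cos(x-t)-\cos t$, Eq. (1.3) gives $g_0=4\sin t$. Up to a translation,
$$G_0=\frac{2(1-\cos t)}{|\sin(T/2)|}.$$
Since $\langle\log(2-2\cos t)\rangle=0$, Theorem 1 yields
$$P_c(M)=32\,\Big|\sin\frac\pi\omega\Big|\,M^{3/2}\,e^{-2\pi\sqrt M/\omega}\,\big[1+O(M^{-(1-\zeta)/2})\big]. \tag{4.4}$$
For $\omega=1/\gamma$, this is the formula of the abstract.

The change $x\mapsto t-x$ exchanges $(M,\omega)$ with $(P,1-\omega)$. It gives the other end of the golden critical curve:
$$M_c(P)=32\,|\sin\pi\gamma|\,P^{3/2}e^{-2\pi\gamma^2\sqrt P}\,\big[1+O(P^{-(1-\zeta)/2})\big].$$

Theorem 1 also measures the effect of a discarded resonance. Add to the weak wave the term $\alpha\cos(2x-t)$, which is the first daughter resonance of Ref. [1]. Then $g_0=4(1+\frac43\alpha)\sin t$. For $\alpha\ne-\frac34$, the threshold (4.4) is divided by $|1+\frac43\alpha|$.

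Applied to the bare amplitudes, the recursion (1.1) would predict a critical curve $MP^\gamma=\text{const}$, which (4.4) rules out. It becomes correct when applied to the amplitudes of the torus. Take $\omega=1/\gamma$, let $q_n$ be the Fibonacci numbers, and let $U_k$ be the Fourier coefficients of the function $U$ of Proposition 6. Define
$$M_n=2q_n\,|\sin(\pi\gamma q_n)|\;|U_{q_n}| .$$

**Theorem 2.** *For the two-wave Hamiltonian with $0<P\le(1-\lambda^{-1+\zeta})\mu_*$, we have, uniformly in $n$ and $P$,*
$$M_n=\rho^{\,q_n}+O(\lambda^{-\zeta/2}),\qquad\text{where }\ \rho=\frac P{\mu_*}\,[1+O(\lambda^{-1})]<1 .$$
*Consequently,*
$$(M_{n+2},M_{n+3})=\big(M_nM_{n+1},\ M_nM_{n+1}^2\big)+O(\lambda^{-\zeta/2}). \tag{4.5}$$

*Proof.* By (A3) below, $g$ is a pure first harmonic. Hence $G=\mathcal G(1-\cos t)$ with $\mathcal G=2/|\sin(T/2)|+O(\varepsilon)$. We can then write
$$E_0=e^m|1-\rho e^{i\theta}|^2,\qquad0<\rho<1,\qquad 2\rho e^m=\mathcal G .$$
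By (2.2), $\rho=\mathcal GPe^{\lambda T}/(64\lambda^3)$, which has the stated form. The replacement of $(\mu,f)$ by $(\mu/b,bf)$ does not change this expression.

Either $s=1$, or $s=e^{m/2}(1-\rho)\ge c\lambda^{-1+\zeta}$. In both cases $\kappa=O(\lambda^{-\zeta})$. Next,
$$v_0=\sum_{k\ne0}\frac{\rho^{|k|}}{|k|}e^{ik\theta},\qquad\text{so that}\qquad2k\,|\sin(kT/2)|\,|u_k|=\rho^k\quad(k\ge1).$$
For $k=q_n$, the factor in front of $|u_k|$ is at most $2\pi$. Proposition 6 gives $U_k-u_k\lesssim\kappa$, which proves the first claim. Equation (4.5) follows from $q_{n+2}=q_{n+1}+q_n$. ∎

Thus (1.1) holds in the limit with $k_1=k_2=1$. Its nontrivial fixed point $(1,1)$ corresponds to $\rho=1$ and has the eigenvalues $\gamma^{2}$ and $\gamma^{-2}$. By Theorem 1, this is where the torus breaks, up to a relative error $O(\lambda^{-1+\zeta})$. These statements do not describe the interior of that window, where the universal value $2.6502$ quoted in Ref. [1] is expected to replace $\gamma^2$.

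## Appendix: return map formulae

We prove Lemma 1. Put
$$y=p/\lambda,\qquad \mathcal E=\lambda H/\mu,\qquad\eta^2=2\mu/\lambda^3,\qquad S=2|\sin(x/2)| .$$
Then $\eta$ is exponentially small, and $\log(1/\eta)=O(\lambda)$. With $x\in[-\pi,\pi]$ as independent variable,
$$y^2=S^2+\eta^2(\mathcal E-\lambda f),\qquad\frac{dt}{dx}=\frac\varepsilon y,\qquad\frac{d\mathcal E}{dx}=\frac{f_t}y. \tag{A1}$$
Since $f(0,t)=0$, the functions $f$, $f_t$, $f_{tt}$ are $O(S)$ on a fixed strip $|\operatorname{Im}t|\le2c_0$.

Start at $x=0$ with data $(t_0,e_0)$ such that $|\operatorname{Im}t_0|\le c_0$, $\operatorname{Re}e_0\ge\lambda^{-3}$ and $|e_0|\le\lambda$. Let $y_0=(S^2+\eta^2e_0)^{1/2}$. Then $|y_0|\ge S$ and $|y_0|^2\ge2S\eta\lambda^{-3/2}$.

As long as $|\operatorname{Im}t|\le2c_0$ and $|y/y_0-1|\le\frac12$, we have $d\mathcal E/dx=O(1)$. Hence $y^2-y_0^2=O(\eta^2\lambda S)$, and $y/y_0-1=O(\eta\lambda^{5/2})$. Splitting the integrals at $S=\eta|e_0|^{1/2}$ shows that
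$$\varepsilon\int_{-\pi}^{\pi}\frac{dx}{|y_0|}=O(1),\qquad\operatorname{Im}\int_0^x\frac{dx}{y_0}=O(1).$$
The two conditions therefore persist on $[-\pi,\pi]$, and
$$t(x)=t_0+\varepsilon\int_0^x\frac{dx}{y_0}+O(\eta^{1/2}). \tag{A2}$$
The expansion of the complete elliptic integral gives
$$\int_{-\pi}^\pi\frac{dx}{y_0}=\log\frac{64}{\eta^2e_0}+O(\eta)=\log\frac{32\lambda^3}{\mu e_0}+O(\eta).$$

Let $\tau(x)=-\log\tan(|x|/4)$. For $\pm x\ge\eta^{1/2}$, we have
$$y/S=1+O(\eta^{1/2}),\qquad t(x)=t(\pm\pi)\mp\varepsilon\tau(x)+O(\eta^{1/2}).$$
The remaining values of $x$ change $\mathcal E$ by $O(\eta^{1/2})$. Thus
$$\mathcal E(\pm\pi)=e_0\pm a_\pm\big(t(\pm\pi)\big)+O(\eta^{1/2}),\qquad a_\pm(t)=\int_0^\pi\frac{f_t\big(\pm x,\,t\mp\varepsilon\tau(x)\big)}{S(x)}\,dx. \tag{A3}$$
On the section, define $E=\mathcal E+a_-(t)$, and put $g=a_++a_-$. Both $a_\pm$ have zero mean. Since $\tau$ is integrable, $g=g_0+O(\varepsilon)$.

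The entry point $(t,E)$ is $O(\eta^{1/2})$-close to $\big(t_0-\frac\varepsilon2\log(64/\eta^2e_0),\,e_0\big)$. By the Cauchy estimates, this relation can be inverted on the domain of Lemma 1. Equations (A2) and (A3) then give (2.1). Exactness follows from the invariance of the Poincaré–Cartan form and from $\langle a_-\rangle=0$. This proves (i).

Part (ii) follows by differentiating (A2). We use the Cauchy estimates for the error, and $\eta^2\int y_0^{-3}dx=O(1/e_0)$ for the main term.

For (iii), fix the crossing time $t_1$ and use the variable $z=\lambda(t-t_1)\le0$. The equation of motion is
$$x_{zz}=\sin x-\mu\varepsilon^2f_x(x,t_1+\varepsilon z).$$
For $\mu=0$ it has the solution $x_0=4\arctan e^z$, with $x_0(0)=\pi$. The bounded solutions of the linearized equation on $z\le0$ are multiples of $x_0'$, and $x_0'(0)\ne0$. Since $\cos x_0\to1$ exponentially, the operator $\partial_z^2-\cos x_0$ with a Dirichlet condition at $z=0$ is invertible on bounded functions. The contraction principle gives a solution with $x(0)=\pi$ that is $O(\mu)$-close to $x_0$ in $C^1$.

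At $z=-2\lambda T$, both $x$ and $x_z$ are $O(\mu)$, so $\mathcal E=O(\lambda^3\mu)$. Integrating $d\mathcal E/dz=f_t$ up to $z=0$ gives $\mathcal E=a_+(t_1)+O(\lambda^3\mu)$. Hence $E=g(t_1)+O(e^{-c\lambda})$. ∎

## References

[1] C. Chandre, H. R. Jauslin and G. Benfatto, *An approximate KAM-renormalization-group scheme for Hamiltonian systems*, arXiv:chao-dyn/9805019.

[2] D. F. Escande and F. Doveil, J. Stat. Phys. **26**, 257 (1981); D. F. Escande, Phys. Rep. **121**, 165 (1985).

[3] J. M. Greene, J. Math. Phys. **20**, 1183 (1979).

[4] H. Koch, Ergodic Theory Dynam. Systems **19**, 475 (1999); Discrete Contin. Dyn. Syst. **11**, 881 (2004).

[5] A. Celletti, A. Giorgilli and U. Locatelli, Nonlinearity **13**, 397 (2000).

[6] J.-Ll. Figueras, A. Haro and A. Luque, Found. Comput. Math. **17**, 1123 (2017); arXiv:1601.00084.

[7] I. Jungreis, Ergodic Theory Dynam. Systems **11**, 79 (1991).

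[8] G. M. Zaslavsky and N. N. Filonenko, Sov. Phys. JETP **27**, 851 (1968); B. V. Chirikov, Phys. Rep. **52**, 263 (1979).

[9] T. Ahn, G. Kim and S. Kim, Physica D **89**, 315 (1996); D. Treschev, Physica D **116**, 21 (1998); G. N. Piftankin and D. V. Treschev, Russian Math. Surveys **62**, 219 (2007).

[10] I. I. Shevchenko, Phys. Lett. A **372**, 808 (2008); arXiv:1312.7099.

[11] R. de la Llave, A. González, À. Jorba and J. Villanueva, Nonlinearity **18**, 855 (2005).

[12] R. S. MacKay and I. C. Percival, Commun. Math. Phys. **98**, 469 (1985); P. L. Boyland and G. R. Hall, Topology **26**, 21 (1987).
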